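\documentclass[10pt, a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{Quasi-linear Stochastic Partial Differential Equations with critical Distributional Drift - Convergence and Freezing of the Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the stochastic heat equation with additive space-time white noise when the drift is the third derivative of a bounded function $V$. This is the regularity $-3$ at which the equation is critical under scaling; the existing theory for general distributional drifts requires regularity above $-3/2$. If $V$ is small in a scale-invariant Carleson norm, we prove that, after one explicit counterterm, the mollified solutions converge in law to a limit which does not depend on the mollifier. This holds in equilibrium, and from any continuous profile shifted by a random constant. Large critical drifts can instead stop the motion: there are $V$ with $|V|\le 1/2$ for which the limit is constant in time.
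\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{SPDE}
\frac{\partial}{\partial t}u=\frac{\partial^2}{\partial x^2}u+b(u)+\sqrt2\,\frac{\partial^2}{\partial t\partial x}W,\qquad (t,x)\in(0,T]\times(0,1),
\end{equation}
driven by space-time white noise, with fixed boundary values $u(t,0)=g_0$ and $u(t,1)=g_1$. We ask how irregular the drift $b$ may be.

For bounded measurable $b$ there is a unique strong solution \cite{GP}, and it is directionally Malliavin differentiable \cite{Nilssen}. For $b$ in the Besov space $\mathcal B^\beta_{q,\infty}$, strong well-posedness holds when $\beta>-1$ and $\beta-1/q\ge-1$, and weak existence when $\beta-1/q>-3/2$, see \cite{ABLM}. Weak uniqueness holds for $b\in C^\beta$ with $\beta>-3/2$, see \cite{BM}. (These papers use other boundary conditions.)

Scaling suggests a much lower threshold. The field $\lambda^{-1}u(\lambda^4t,\lambda^2x)$ solves the same equation with drift $\lambda^3b(\lambda\,\cdot)$. If $b=\frac12V'''$, this only replaces $V$ by $V(\lambda\,\cdot)$. Thus third derivatives of bounded functions are critical: their effect need not decrease at small scales.

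We treat drifts $b=\frac12V'''+B'$ with $V$ and $B$ bounded and measurable. Given mollifications $V_n$ and $B_n$, we solve (\ref{SPDE}) with
\begin{equation}\label{drift}
b_n=\tfrac12V_n'''+B_n'-V_n'V_n''.
\end{equation}
The last term is a counterterm. It has a limit when $V\in H^1_{loc}$, but not in general. We measure $V$ by the scale-invariant quantity
\begin{equation}\label{norm}
[V]^2=\sup_{a\in\R,\,R>0}\frac1R\int_{a-R}^{a+R}\int_0^R\osc(V;c,r)^2\,\frac{dr}{r}\,dc,
\end{equation}
where $\osc(V;c,r)$ is the oscillation of $V$ on $(c-r,c+r)$. This is modelled on the Dahlberg--Kenig--Pipher condition for elliptic operators \cite{KP}. Our contributions are the following.

\begin{itemize}
\item
If $[V]$ is below an absolute constant, the stationary solutions converge in law to a Markov process which depends only on $(V,B)$ and retains the full noise. Every compactly supported $b\in\mathcal B^{-3+1/q}_{q,1}$, $q<\infty$, admits such a decomposition, however large it is. This closes the distance from $-3/2$ to the critical line $\beta-1/q=-3$.

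\item
Small multiples of $\delta''$ are covered, and give an SPDE which is reversible for the skew Brownian bridge. The skew heat equation of \cite{BZ,ABLM} has drift $\delta$; as noted in \cite{LLZ}, it is subcritical, unlike skew Brownian motion. The earlier critical examples known to us are the reflected and Bessel equations \cite{NP,EZ}, whose treatment uses convexity or exact formulas.

\item
Boundedness of $V$ is not enough. There are $V$ with $|V|\le1/2$ for which the stationary solutions converge to a field that does not move at all. So the critical class contains both well-posed and degenerate equations. Slowing down by many scales is known for finite-dimensional diffusions in unbounded potentials \cite{BO}; here a bounded $V$ stops the motion completely.

\item
The convergence comes from Mosco convergence of gradient Dirichlet forms. This is known for log-concave measures \cite{ASZ} and for certain non-convex perturbations of Gaussian measures \cite{BZ,GW}. Our limiting measures may be singular with respect to the Brownian bridge, and even closability has to be proved.
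\end{itemize}

All our convergence statements are in law, and we do not address pathwise uniqueness. Out of equilibrium we allow any continuous initial profile, but we shift it by a random constant. We do not know whether $[V]$ can be replaced by $\|V\|_\infty$ in the smallness condition.

The proofs rest on the following ideas. As in \cite{Nilssen}, we look for estimates on the smooth equation which involve no derivatives of the coefficients. With the choice (\ref{drift}) and $B_n=0$, the reversible measure is the bridge of the diffusion $dX=-V_n'(X)dx+d\beta$, see \cite{HSV}. We build this bridge by successive conditional quantiles at dyadic points, as in \cite{KMT}, and differentiate it with respect to an endpoint. Each dyadic level produces an error of the size of the local oscillation of $V$. At critical regularity these errors do not decay with the level. However, they are governed by a martingale, so only their squares accumulate, and the squares are controlled by (\ref{norm}). It follows that conditioning on a randomly shifted grid is a smoothing operator with bounds independent of $n$.

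For freezing, we show that a fast oscillation of the diffusion's speed measure creates additional friction. When this is repeated over many scales, the friction diverges because an explicit constant exceeds the constant in Hardy's inequality.

\bigskip

Section \ref{Basic} recalls what we need about Dirichlet forms, and Section \ref{Frame} sets up the approximations. Section \ref{Heat} contains estimates for one-dimensional heat kernels, which we turn into estimates for whole bridges in Section \ref{Free}. The two main results, Theorems \ref{Main} and \ref{Freeze}, are stated and proved in Sections \ref{Small} and \ref{Large}.

\section{Basic concepts of Dirichlet forms}\label{Basic}

Let $H=L^2(0,1)$, and let $\cX$ be the space of continuous paths on $[0,1]$ from $g_0$ to $g_1$ with the uniform metric. We write $C^1_b$ for the bounded functions $F$ on $H$ with a bounded continuous gradient $DF$. For a probability measure $\nu$ on $\cX$ put
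$$
\cE_\nu(F)=\int\|DF\|_H^2\,d\nu,\qquad F\in C^1_b .
$$
Let $\mathbb G(\nu)$ be the closure of $\{(F,DF):F\in C_b^1\}$ in $L^2(\nu)\times L^2(\nu;H)$. The form is closable if $(0,G)\in\mathbb G(\nu)$ implies $G=0$. We then use the same symbol for the closure, which is $+\infty$ outside its domain.

Let $\nu_n\to\nu$ weakly. A sequence $F_n\in L^2(\nu_n)$, real or $H$-valued, \emph{converges weakly} to $F\in L^2(\nu)$ if its norms are bounded and $\int\langle F_n,Y\rangle d\nu_n\to\int\langle F,Y\rangle d\nu$ for every bounded continuous $Y$. Bounded sequences have weakly convergent subsequences, and the norm is weakly lower semicontinuous. The convergence is \emph{strong} if the norms also converge. In that case $\|F_n-Y\|_{L^2(\nu_n)}\to\|F-Y\|_{L^2(\nu)}$ for every such $Y$.

\begin{thm}[{\cite[Theorem 2.4]{KS}}]\label{KS}
Suppose that $\cE_{\nu_n}$ and $\cE_\nu$ are closable, and that $\cE_\nu(F)\le\liminf\cE_{\nu_n}(F_n)$ whenever $F_n\to F$ weakly. Then the resolvents and semigroups converge strongly: applied to a strongly convergent sequence $F_n\to F$, they converge strongly to the limiting operator applied to $F$.
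\end{thm}

The second condition of Mosco convergence is automatic here, since $\cE_{\nu_n}\to\cE_\nu$ on the core $C^1_b$. Multiplication by a bounded continuous function preserves strong convergence. Hence the theorem gives convergence of the finite-dimensional distributions of the stationary Markov processes.

\section{Framework and approximations}\label{Frame}

For a bounded Borel function $V$ define the scale function $s$ and the speed density $m$ by
$$
s(a)=\int_0^ae^{2V},\qquad m(s(a))=e^{-4V(a)}.
$$
Let $y$ be the diffusion with generator $\frac1{2m}\partial^2$, that is, a Brownian motion $\beta$ run with the inverse of the clock $\int m(\beta)$. Its time variable is the space variable $x$ of (\ref{SPDE}). Let $k_\ell(a,c)$ be its symmetric transition density with respect to $m(c)dc$.

We denote by $\mu$ the law of $u=s^{-1}(y)$, where $y$ is the bridge on $[0,1]$ from $s(g_0)$ to $s(g_1)$. Adding a constant to $V$ does not change $\mu$. We also define the probability measure
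$$
\nu(du)\propto\exp\Big\{\int_0^1B(u(x))dx\Big\}\mu(du).
$$
An index $n$ refers to $(V_n,B_n)$. We say that $V_n\to V$ \emph{boundedly} if the sequence is uniformly bounded and converges in $L^1_{loc}$.

In the coordinate $\int m$ the generator is $\frac12\partial(m\,\partial)$. We may therefore use the theory of uniformly elliptic operators in divergence form \cite{Stroock}. It gives two-sided Gaussian bounds for $k$, and the local lower bound for the killed kernel, with constants depending only on $\|V\|_\infty$. It also shows that the kernels converge locally uniformly when $V_n\to V$ boundedly. In that case the formula for the marginals of a bridge yields the following facts.

\begin{itemize}
\item[(F1)] $\int|u(x)-u(x')|^pd\mu_n\le C_p|x-x'|^{p/2}$. For $x$ in a compact subset of $(0,1)$, the density of $u(x)$ has a Gaussian upper bound independent of $n$ and $x$.
\item[(F2)] For $0<x_1<\dots<x_N<1$, the densities of $(u(x_1),\dots,u(x_N))$ are locally bounded above and below, uniformly in $n$, and they converge in $L^1$. Thus $\mu_n\to\mu$. The measure $\mu$ has full support in $\cX$.
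\end{itemize}

Suppose also that $B_n\to B$ boundedly. The densities $d\nu_n/d\mu_n$ are then bounded above and below. They converge strongly, as one sees from (F1) by approximating $B$ with continuous functions. Hence $\nu_n\to\nu$, weak convergence of functions has the same meaning for $\nu_n$ and $\mu_n$, and $\mathbb G(\nu)=\mathbb G(\mu)$.

We call a function \emph{smooth} if it and all its derivatives are bounded. For smooth $V_n,B_n$, equation (\ref{SPDE}) with drift (\ref{drift}) has a unique continuous solution $u^n$, which is nondecreasing in the initial and boundary data. By Girsanov's theorem and It\^o's formula, the density of $\nu_n$ with respect to the Brownian bridge is proportional to
$$
\exp\Big\{\int_0^1\big(\tfrac12V_n''-\tfrac12V_n'^2+B_n\big)(u(x))\,dx\Big\}.
$$
The integrand is a primitive of $b_n$. So $\nu_n$ is reversible, and the Dirichlet form of $u^n$ is the closure of $\cE_n:=\cE_{\nu_n}$, see \cite[Chapter 12]{DZ} and \cite{HSV}. The \emph{stationary solution} is the one with initial law $\nu_n$. We write $u^n_t=u^n(t,\cdot)$. By the spectral theorem, the stationary solution satisfies
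\begin{equation}\label{energy}
E|F(u^n_t)-F(u^n_0)|^2\le2t\,\cE_n(F).
\end{equation}

\begin{lemma}\label{tight}
If $V_n$ and $B_n$ are smooth and uniformly bounded, the stationary solutions are tight in $C([0,T]\times[0,1])$.
\end{lemma}

\begin{proof}
The forward-backward martingale decomposition of \cite{LZ} gives $\|\langle u^n_t-u^n_{t'},h\rangle\|_{L^p}\le C_p\|h\|_H|t-t'|^{1/2}$. Let $h$ be the uniform probability density on an interval of length $r$ containing $x$. With (F1) we get
$$
\|u^n(t,x)-u^n(t',x)\|_{L^p}\le C_p\big(r^{1/2}+r^{-1/2}|t-t'|^{1/2}\big).
$$
For $|t-t'|\le1$ choose $r=|t-t'|^{1/2}$, and apply Kolmogorov's criterion.
\end{proof}

By \emph{mollifications} we mean convolutions with any sequence of smooth probability densities whose supports shrink to $\{0\}$. We use the norm (\ref{norm}) through the quantities
$$
\delta(y,r)=\sup_{c}\frac{|m(c)-m(y)|}{(1+|c-y|/r)^{1/2}},\qquad
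\Gamma(a,R)=\frac1R\int_\R e^{-|y-a|/R}\int_0^R\delta(y,r)^2\frac{dr}r\,dy .
$$
The triangle inequality gives
\begin{equation}\label{doubling}
\delta(y,r)^2\le4\Big(1+\frac{r+|y-y'|}{r'}\Big)\delta(y',r')^2 .
\end{equation}

\begin{lemma}\label{carleson}
(i) We have $\sup V-\inf V\le C[V]$, and mollification does not increase $[V]$. For $1\le q<\infty$, $[V]$ is at most $C_q$ times the $q$-variation norm of $V$ on $\R$.

(ii) Let $[V]\le\epsilon\le1$, and add a constant to $V$ so that $|V|\le C\epsilon$. Then $|m-1|\le C\epsilon$ and $\Gamma\le C\epsilon^2$. The same holds for mollifications $V_n$, and
\begin{equation}\label{vanish}
\lim_{R\to0}\ \sup_n\int_\R e^{-|a|}\,\Gamma_n(a,R)\,da=0 .
\end{equation}
\end{lemma}

\begin{proof}
(i) If $|c-a|\le R/4$ and $r\ge R/2$, then $\osc(V;c,r)\ge\osc(V;a,R/4)$. Letting $R\to\infty$ gives the first claim. The second follows from Jensen's inequality,
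\begin{equation}\label{jensen}
\osc(V*\rho;\cdot,r)^2\le\rho*\osc(V;\cdot,r)^2.
\end{equation}
For the third we may assume $q\ge2$. Summing over disjoint intervals gives $\int_\R\osc(V;c,r)^qdc\le2r\|V\|_{q\text{-var}}^q$. By H\"older's inequality, the mean of $\osc(V;\cdot,r)^2$ over an interval of length $2R$ is at most $(r/R)^{2/q}\|V\|^2_{q\text{-var}}$. This is integrable against $dr/r$.

(ii) Since $s$ is bi-Lipschitz, $[m]\le C\epsilon$. We have
$$
\delta(y,r)^2\le2\sum_{j\ge0}2^{-j}\osc(m;y,2^jr)^2 .
$$
The integral of $\osc(m;y,2^jr)^2\,dy\,dr/r$ over $|y-a|\le R$, $r\le R$, is at most $C(1+j)\epsilon^2R$. This gives $\Gamma\le C\epsilon^2$. For $R\le1/2$, the integral in (\ref{vanish}) is at most
$$
C\sum_{j\ge0}2^{-j}\int_\R e^{-|y|}\int_0^{2^jR}\osc(m_n;y,r)^2\frac{dr}r\,dy .
$$
By the previous bound, large $j$ and large $|y|$ contribute little, uniformly in $n$ and $R$. By (\ref{jensen}), the rest is bounded by a constant times $\int_{-L}^L\int_0^{LR}\osc(V;c,r)^2\frac{dr}rdc$ for a fixed $L$. This tends to zero with $R$.
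\end{proof}

\section{Heat kernel estimates}\label{Heat}

In this section $m$ is smooth and
\begin{equation}\label{hyp}
|m(y)-1|\le\min\{\epsilon,\ \delta(1+|y|/R)^{1/2}\},\qquad y\in\R,
\end{equation}
for some numbers $R\ge1$ and $\delta\le\epsilon$, with $\epsilon$ sufficiently small. All constants are absolute. In particular they do not depend on $R$, so the estimates cover bridges of arbitrary slope. Put
$$
\Sigma=\{z\ne0:|\arg z|\le3\pi/8\},\qquad \omega(z)=\min\{\epsilon,\delta(1+|z|^{-1/2})\}.
$$
Let $G_z$ be the kernel of $(\frac{z^2}2-\frac1{2m}\partial^2)^{-1}$ with respect to $m(c)dc$.

\begin{lemma}\label{riccati}
There are functions $\kappa_\pm(z,y)$, holomorphic near $\Sigma$ and real for real $z$, such that with $\kappa=(\kappa_++\kappa_-)/2$ and $a<c$,
$$
G_z(a,c)=\frac{\exp\{-\int_a^c\kappa(z,y)dy\}}{\sqrt{\kappa(z,a)\kappa(z,c)}},\quad
\partial_aG_z=\kappa_-(z,a)G_z,\quad \partial_cG_z=-\kappa_+(z,c)G_z .
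$$
For $|y|\le R$ and $z,z'\in\Sigma$,
\begin{gather}
|\kappa_\pm/z-1|+|\partial_z\kappa_\pm-1|+|z\,\partial_z^2\kappa_\pm|\le C\omega(z),\label{k1}\\
|\kappa_\pm(z,y)-\kappa_\pm(z',y)-(z-z')|\le C\delta(1+|z-z'|).\label{k2}
\end{gather}
\end{lemma}

\begin{proof}
For $|\arg z|<7\pi/16$ consider
$$
\eta_\pm(y)=z\int_0^\infty e^{-2zr}(m-1-\eta_\pm^2)(y\pm r)\,dr .
$$
The right hand side is a contraction on a ball of radius $C\epsilon$ in $L^\infty$, and the fixed point is holomorphic in $z$. The weight $w(y)=(1+|y|/R+1/|z|)^{1/2}$ satisfies $w(y\pm r)\le w(y)(1+r|z|)^{1/2}$. Hence $\|\eta_\pm/w\|_\infty\le C\delta+C\epsilon\|\eta_\pm/w\|_\infty$, and so $|\eta_\pm|\le C\delta w$.

Put $\kappa_\pm=z(1+\eta_\pm)$. Cauchy's estimates give (\ref{k1}), and integration along a segment gives (\ref{k2}). We have $\kappa_\pm^2\mp\partial_y\kappa_\pm=z^2m$ and $\mathrm{Re}\,\kappa_\pm\ge|z|/C$. Therefore $\exp\{\mp\int\kappa_\pm\}$ solves $f''=z^2mf$ and decays at $\pm\infty$. This gives $G_z(a,c)=\kappa(z,a)^{-1}\exp\{-\int_a^c\kappa_+\}$. The stated formulas follow from $\kappa_\pm=\kappa\pm\frac12\partial_y\log\kappa$.
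\end{proof}

Extend $\kappa$ to real $z$ as an odd function; (\ref{k2}) remains true for real $z,z'$. Define $v=v_\ell(a,c)$ and $S_\ell(a,c)$ by
\begin{equation}\label{saddle}
\ell v=\int_a^c\partial_z\kappa(v,y)dy,\qquad S_\ell(a,c)=\int_a^c\kappa(v,y)dy-\frac{\ell v^2}2,
\end{equation}
with $v=0$ if $a=c$. By (\ref{k1}), every root has the form $v=(1+O(\epsilon))(c-a)/\ell$. At such points the difference of the two sides has derivative $\ell(1+O(\epsilon))$ in $v$. So there is exactly one root, and $\partial_cS_\ell(a,c)=\kappa(v,c)$.

\begin{lemma}\label{kernel}
For $0<\ell\le1$ and $a,c,c'\in[-R,R]$,
\begin{align}
v_\ell(a,c)-v_\ell(a,c')&=(c-c')/\ell+O\big(\delta(1+|c-c'|/\ell)\big),\label{h1}\\
k_\ell(a,c)&=(2\pi\ell)^{-1/2}e^{-S_\ell(a,c)}(1+O(\delta)),\label{h2}\\
\ell\,\partial_a\partial_c\log k_\ell(a,c)&=1+O(\delta).\label{h3}
\end{align}
\end{lemma}

\begin{proof}
Differentiating (\ref{saddle}) gives $\ell\,\partial_cv=1+O(\omega(|v|))$. Here $\omega(|v|)\le C\delta(1+(\ell/|c-a|)^{1/2})$, and integration in $c$ gives (\ref{h1}).

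For the other claims we may assume $a<c$, by symmetry and continuity. Inverting the Laplace transform,
$$
k_\ell(a,c)=\frac1{2\pi i}\int e^{\ell z^2/2}G_z(a,c)\,z\,dz,\qquad z=v+\ell^{-1/2}\zeta,
$$
where $\zeta$ runs upwards along the two rays $\arg\zeta=\pm3\pi/8$. On this contour $|z|\ge\max\{v,|\zeta|\}$ and $\mathrm{Re}\,\zeta^2=-|\zeta|^2/\sqrt2$.

Let $\varphi(z)=\ell z^2/2-\int_a^c\kappa(z,y)dy$. Then $\varphi(v)=-S_\ell(a,c)$ and $\varphi'(v)=0$. Since $c-a\le2\ell|z|$, (\ref{k1}) gives $\varphi''(z)=\ell(1+O(\omega(z)))$. By Taylor's formula,
$$
|\varphi(z)-\varphi(v)-\zeta^2/2|\le C\min\{\epsilon|\zeta|^2,\ \delta(1+|\zeta|^2)\}.
$$
Thus $k_\ell=(2\pi\ell)^{-1/2}e^{-S_\ell}\int d\varrho$, where the complex measures
$$
d\varrho=\frac{z\,e^{\varphi(z)-\varphi(v)}}{\sqrt{\kappa(z,a)\kappa(z,c)}}\frac{d\zeta}{i\sqrt{2\pi}},\qquad d\varrho_0=e^{\zeta^2/2}\frac{d\zeta}{i\sqrt{2\pi}}
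$$
satisfy $\int(1+|\zeta|)^2d|\varrho-\varrho_0|\le C\delta$. The moments of $\varrho_0$ of order $0,1,2$ are $1,0,-1$. This proves (\ref{h2}).

Now differentiate the inversion formula with the contour held fixed. We find that $\partial_a\partial_c\log k_\ell$ is minus the covariance of $\kappa_-(z,a)$ and $\kappa_+(z,c)$ under $\varrho/\int d\varrho$. By (\ref{k2}), each of these functions equals a constant plus $\ell^{-1/2}(\zeta+O(\delta(1+|\zeta|)))$. This proves (\ref{h3}).
\end{proof}

Consider the bridge on $[0,1]$ from $a$ to $a'$. Its value at $x\in(0,1)$ has density
$$
\pi(c)=m(c)k_x(a,c)k_{1-x}(a',c)/k_1(a,a').
$$
We realise this value as the quantile $q(a,a',U)$, with $U$ uniform on $(0,1)$. The next proposition is the only result of this section that is used later.

\begin{prop}\label{bridge}
Let $a,a'\in[-R,R]$. There is a curve $(c_x)_{x\in[0,1]}$ from $a$ to $a'$ with $\frac{d}{dx}c_x=(1+O(\epsilon))(a'-a)$ such that
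\begin{equation}\label{gauss}
\pi(c)\le C\sigma^{-1}e^{-3\xi^2/8},\qquad \sigma^2=x(1-x),\quad\xi=(c-c_x)/\sigma .
\end{equation}
Moreover, $q$ is $C^1$ in $(a,a')$ and
\begin{equation}\label{quantile}
E|\partial_aq-(1-x)|^2+E|\partial_{a'}q-x|^2\le C\delta^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $v^*=v_1(a,a')$ and define $c_x$ by $\int_a^{c_x}\partial_z\kappa(v^*,y)dy=xv^*$, with $c_x=a$ if $a=a'$. This curve has the stated speed, and $v_x(a,c_x)=v^*=-v_{1-x}(a',c_x)$.

Fix $c\in\R$. The hypothesis (\ref{hyp}) also holds with $R(1+|\xi|)$ in place of $R$ and $\delta'=\min\{\epsilon,\delta(1+|\xi|)\}$ in place of $\delta$. Since $|c|\le R(1+|\xi|)$, Lemma \ref{kernel} applies at $c$ with errors $\delta'$. By (\ref{h1}),
$$
v_x(a,c)+v_{1-x}(a',c)=\xi/\sigma+O\big(\delta'(1+|\xi|/\sigma)\big).
$$
By (\ref{k2}) and oddness, the same formula holds for $\partial_c[S_x(a,c)+S_{1-x}(a',c)]$. We integrate from $c_x$, use (\ref{h2}) and normalise. The result is
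\begin{equation}\label{density}
\pi(c)=\frac1{\sigma\sqrt{2\pi}}\exp\big\{-\xi^2/2+O(\delta'(1+\xi^2))\big\},
\end{equation}
which implies (\ref{gauss}).

Let $\psi(c)=\partial_a\log k_x(a,c)$ and $\bar\psi=\int\psi\pi$, so that $\partial_a\pi=(\psi-\bar\psi)\pi$. By (\ref{h3}), $\psi(c)-\psi(c_x)=\frac\sigma x\xi(1+O(\delta'))$. With (\ref{density}) this gives
$$
\psi(c)-\bar\psi=\tfrac\sigma x\big(\xi+O(\delta(1+\xi^2))\big).
$$
The implicit function theorem shows that $q$ is $C^1$ and that $\partial_aq=\alpha(q)$, where
$$
\alpha(c)=\frac1{\pi(c)}\int_c^\infty(\psi-\bar\psi)\pi=-\frac1{\pi(c)}\int_{-\infty}^c(\psi-\bar\psi)\pi .
$$
Insert (\ref{density}) in the first expression if $\xi\ge0$, and in the second if $\xi<0$. The main term is $\sigma^2/x=1-x$, and the error is at most $C\delta(1+|\xi|)^4e^{C\epsilon\xi^2}\le C\delta e^{\xi^2/8}$. Together with (\ref{gauss}) this gives (\ref{quantile}) for $a$. The case of $a'$ is symmetric.
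\end{proof}

\section{Derivative free estimates for bridges}\label{Free}

In this section $V$ is smooth, $[V]\le\epsilon$ and $|V|\le C\epsilon$, with $\epsilon$ sufficiently small. For a bridge $y$ on an interval $J$, with left and right end values $a$ and $a'$, put
$$
R_J=|J|^{1/2}+|a-a'|,\qquad\delta_J=\delta(a,R_J),\qquad\Gamma_J=\Gamma(a,R_J).
$$
Rescale $J$ to $[0,1]$ and replace $y$ by $(m(a)/|J|)^{1/2}(y-a)$. The new speed density is a rescaling of $m/m(a)$, and it satisfies (\ref{hyp}) with $\delta\le C\delta_J$. Hence (\ref{quantile}) holds on $J$ with right hand side $C\delta_J^2$.

Let $X$ be an independent uniform point of $J$. Let $J_k$ be the dyadic subinterval of $J$ of generation $k$ which contains $X$, and write $\delta_k=\delta_{J_k}$.

\begin{lemma}\label{along}
$E\sum_{k\ge0}\delta_k^2\le C\,\Gamma_J$.
\end{lemma}

\begin{proof}
By Brownian scaling we may take $J=[0,1]$. Put $d=|a-a'|$, $R=1+d$ and $r_k=2^{-k/2}+2^{-k}d$. Condition on $X=x$ and $y(x)=c$, and let $l$ be the left end of $J_k$. Proposition \ref{bridge}, applied to the bridge on $[0,x]$, bounds the conditional mean of $|y(l)-c|$ by
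$$
C\big(\sqrt{x-l}+(x-l)|c-a|/x\big).
$$
We have $|c-a|\le2xd+\sqrt x|\xi|$ and $x-l\le\min\{x,2^{-k}\}$, so this is at most $Cr_k(1+|\xi|)$. The same holds at the right end. By (\ref{doubling}) and (\ref{gauss}),
\begin{equation}\label{occ}
E\delta_k^2\le C\int_\R\delta(c,r_k)^2\int_0^1\sigma^{-1}e^{-\xi^2/4}\,dx\,dc .
\end{equation}

Let $c_{x_0}$ be the point of the curve nearest to $c$. Since $\sigma\le1/2$,
$$
\xi^2/8\ge|c-c_{x_0}|^2/2\ge|c-a|/R-2 .
$$
Also $|c-c_x|\ge d|x-x_0|/2$, so that $|\xi|\ge d|\sqrt x-\sqrt{x_0}|/2$. Substituting $\sqrt x$ gives $\int_0^{1/2}\sigma^{-1}e^{-\xi^2/8}dx\le C/R$, and the other half is symmetric. The inner integral in (\ref{occ}) is therefore at most $CR^{-1}e^{-|c-a|/R}$.

Finally, $r_0=R$ and $\sqrt2\le r_k/r_{k+1}\le2$. Hence (\ref{doubling}) gives $\sum_k\delta(c,r_k)^2\le C\int_0^R\delta(c,r)^2dr/r$.
\end{proof}

We now construct the bridge on $J$ from independent uniform variables, choosing the value at each dyadic midpoint as a conditional quantile. Let $y_K$ be the linear interpolation after $K$ generations. With the uniform variables held fixed, $y_K$ is a $C^1$ function of $(a,a')$. Let $e$ be the affine function on $J$ which equals $1$ at the left end and $0$ at the right end.

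\begin{lemma}\label{transport}
For every $K$,
$$
E\int_J\big(|\partial_ay_K-e|^2+|\partial_{a'}y_K-(1-e)|^2\big)dx\le C|J|\,\Gamma_J .
$$
\end{lemma}

\begin{proof}
We treat $\partial_a$; the other term is handled in the same way. Let $\cG_k$ be generated by $J_k$ and the uniform variables used in $y_k$. Applying Lemma \ref{along} on $J_k$ gives
\begin{equation}\label{cond}
E\Big[\sum_{j\ge k}\delta_j^2\,\Big|\,\cG_k\Big]\le C\epsilon^2 .
\end{equation}
Let $p_k,p_k'$ be the values of $\partial_ay_k-e$ at the two ends of $J_k$, so that $p_0=p_0'=0$. Put
$$
A_k=|p_k|+|p_k'|,\quad S_k=\tfrac12(p_k+p_k'),\quad\Delta_k=p_k'-p_k,\quad\tau_k=\delta_k(1+A_k).
$$
By the chain rule and (\ref{quantile}), the value of $\partial_ay_{k+1}-e$ at the midpoint of $J_k$ is $S_k+\eta_k$, with $E[\eta_k^2|\cG_k]\le C\tau_k^2$. In particular $\Theta:=E\sum_{k\le K}\tau_k^2$ is finite. We have
\begin{equation}\label{rec}
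\Delta_{k+1}=\tfrac12\Delta_k\pm\eta_k,\qquad S_{k+1}-S_k=\mp\tfrac14\Delta_k+\tfrac12\eta_k .
\end{equation}
The first relation gives $E\sum_{k\le K}\Delta_k^2\le C\Theta$.

To control $S_k$ we compare it with a martingale. The variable $\Phi_k=E[y(X)|\cG_k]$ is the expected average of the bridge on $J_k$, and is a function of its two end values. Integrating (\ref{quantile}) over $x$ shows that both partial derivatives of this function are $\frac12+O(\delta_k)$. Therefore
$$
M_k:=\partial_a\Phi_k-E[e(X)|\cG_k]=S_k+O(\tau_k).
$$
We may differentiate the identity $\Phi_k=E[\Phi_{k+1}|\cG_k]$ in $a$, because the conditional second moments of $\partial_a\Phi_{k+1}$ are locally bounded in $a$. Hence $M_k$ is a martingale. By (\ref{rec}) and orthogonality of its increments, $EM_K^2\le C\Theta$. With $A_k^*=\max_{j\le k}A_j$, Doob's inequality now gives
$$
E(A_K^*)^2\le C\Theta .
$$
On the other hand, summation by parts and (\ref{cond}) give
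$$
E\sum_{k\le K}\delta_k^2A_k^2\le E\sum_{j=1}^K\big((A_j^*)^2-(A_{j-1}^*)^2\big)\sum_{k\ge j}\delta_k^2\le C\epsilon^2E(A_K^*)^2 .
$$
Thus $\Theta\le C\Gamma_J+C\epsilon^2\Theta$, and so $\Theta\le C\Gamma_J$ for small $\epsilon$. Since $|\partial_ay_K(X)-e(X)|\le A_K$, the lemma follows.
\end{proof}

Let $0=x_0<\dots<x_{N+1}=1$ have mesh at most $\ell$. For $1\le i\le N$, let $e_i$ be the hat function at $x_i$, and let $\Gamma_i$ be the sum of $\Gamma_J$ over the two adjacent intervals. Write $E_{\mathbf a}$ for the expectation under $\mu$ given $(u(x_1),\dots,u(x_N))=\mathbf a$.

\begin{cor}\label{grid}
For $F\in C^1_b$ the function $f(\mathbf a)=E_{\mathbf a}F$ is Lipschitz, and almost everywhere
$$
\big|\partial_if-E_{\mathbf a}\langle DF,e_i\rangle\big|^2\le C\ell\,\Gamma_i\ E_{\mathbf a}\int_{x_{i-1}}^{x_{i+1}}|D_xF|^2dx .
$$
\end{cor}

\begin{proof}
Construct independent bridges on all the intervals, with end values $s(a_j)$, and put $u_K=s^{-1}(y_K)$. Let $Z$ be the derivative of $y_K$ with respect to $s(a_i)$. Then $\partial_{a_i}u_K=(m(y_K)/m(s(a_i)))^{1/2}Z$. This vanishes outside the two intervals adjacent to $x_i$. On each such interval $J$,
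$$
|\partial_{a_i}u_K-e_i|\le C|Z-e_i|+C\delta_J\big(1+|y_K-s(a_i)|/R_J\big)^{1/2}.
$$
We have $E|y_K-s(a_i)|\le CR_J$ by (\ref{gauss}), and $\delta_J^2\le C\Gamma_J$ by Lemma \ref{along}. So Lemma \ref{transport} gives $E\|\partial_{a_i}u_K-e_i\|_H^2\le C\ell\,\Gamma_i$.

Now integrate $\partial_{a_i}F(u_K)=\langle DF(u_K),\partial_{a_i}u_K\rangle$ over an interval of values of $a_i$, take expectations and use the Cauchy--Schwarz inequality. As $K\to\infty$ we have $u_K\to u$ uniformly. We obtain the claimed bound in integrated form, and Lebesgue's differentiation theorem finishes the proof.
\end{proof}

\section{Convergence when the drift is critical and small}\label{Small}

Let $\epsilon_0$ be an absolute constant small enough for Section \ref{Free}. We assume $[V]\le\epsilon_0$, normalise $V$ as in Lemma \ref{carleson}, and let $V_n$ be mollifications of $V$. The main step is to show that weak limits of gradients are gradients.

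\begin{prop}\label{key}
Let $F_n\in C^1_b$, and suppose that $F_n\to F$ and $DF_n\to G$ weakly along $\mu_n\to\mu$. Then $(F,G)\in\mathbb G(\mu)$, and $G=0$ if $F=0$.
\end{prop}

\begin{proof}
Let $\ell=1/N$. For $\theta\in(0,\ell)$ we use the grid $x_i=\theta+(i-1)\ell$, $1\le i\le N$. As $\theta$ and $i$ vary, $x_i$ covers almost every point of $(0,1)$ once. Let $\mathbf u^\theta=(u(x_1),\dots,u(x_N))$, and let $u^\theta\in\cX$ be the linear interpolation. Let $p_n(\theta,\mathbf a)$ and $p(\theta,\mathbf a)$ be the densities of $\mathbf u^\theta$ under $\mu_n$ and $\mu$. For a function $f(\theta,\mathbf a)$ define
$$
Qf(u)=\frac1\ell\int_0^\ell f(\theta,\mathbf u^\theta)d\theta,\qquad \mathcal Df(u)(x_i)=\frac1\ell\,\partial_if(\theta,\mathbf u^\theta).
$$
Then
\begin{equation}\label{Q}
\|Qf\|^2_{L^2(\mu)}\le\frac1\ell\iint f^2p,\qquad\|\mathcal Df\|^2_{L^2(\mu;H)}=\frac1{\ell^2}\iint|\nabla_{\mathbf a}f|^2p .
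\end{equation}
If $f\in C_c^\infty((0,\ell)\times\R^N)$, then $Qf\in C^1_b$ and $DQf=\mathcal Df$. The weight $p$ is locally bounded above and below. Cutting off and mollifying therefore shows that $(Qf,\mathcal Df)\in\mathbb G(\mu)$ whenever both integrals in (\ref{Q}) are finite.

Let $f_n(\theta,\cdot)$ and $f^\ell(\theta,\cdot)$ be the conditional expectations of $F_n$ and $F$ given $\mathbf u^\theta$, under $\mu_n$ and $\mu$ respectively. Testing against $Q\psi$ with $\psi\in C_c^\infty$ and using (F2), we see that $f_n\to f^\ell$ weakly in $L^2_{loc}$. By Corollary \ref{grid},
$$
\frac1{\ell^2}\iint|\nabla_{\mathbf a}f_n|^2p_n\le C\cE_{\mu_n}(F_n)\le C,
$$
uniformly in $n$ and $\ell$. Hence $\sqrt{p_n}\,\nabla_{\mathbf a}f_n\to\sqrt p\,\nabla_{\mathbf a}f^\ell$ weakly in $L^2$. It follows that $(Qf^\ell,\mathcal Df^\ell)\in\mathbb G(\mu)$, and that $\mathcal Df^\ell$ is bounded in $L^2(\mu;H)$ uniformly in $\ell$.

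The map $F\mapsto Qf^\ell$ is a contraction of $L^2(\mu)$. As $\ell\to0$ it tends to the identity on bounded Lipschitz functions, because $u^\theta\to u$. Thus $Qf^\ell\to F$ in $L^2(\mu)$. Since $\mathbb G(\mu)$ is weakly closed, both claims will follow if $\mathcal Df^\ell\to G$ weakly.

Let $Y(u,x)$ be bounded and continuous, and put
$$
Y^\ell(u)(x_i)=Y(u^\theta,x_i),\qquad Y_\ell(u)=\frac1\ell\int_0^\ell\sum_iY(u^\theta,x_i)\,e_i\,d\theta .
$$
Both fields converge to $Y$ in $L^2(\mu;H)$. Corollary \ref{grid} and the Cauchy--Schwarz inequality give
$$
\Big|\int\langle\mathcal Df_n,Y^\ell\rangle d\mu_n-\int\langle DF_n,Y_\ell\rangle d\mu_n\Big|^2\le C\gamma(\ell),\quad
\gamma(\ell):=\sup_n\int_0^\ell\sum_iE_{\mu_n}\Gamma_i\,d\theta .
$$
Letting $n\to\infty$, we get the same bound with $f^\ell,G,\mu$ in place of $f_n,DF_n,\mu_n$.

It remains to show that $\gamma(\ell)\to0$. Since $\Gamma$ is bounded, the intervals within distance $\eta$ of the boundary contribute at most $C(\eta+\ell)$. Let $J$ be one of the other intervals, with left end value $a$, and let $L\ge1$. By (F1), the event $R_J>L\sqrt\ell$ has probability at most $C/L$. Outside this event $\Gamma_J\le L\,\Gamma_n(a,L\sqrt\ell)$. The density of $a$ is at most $C_\eta e^{-|a|}$. So (\ref{vanish}) gives $\limsup_{\ell\to0}\gamma(\ell)\le C(\eta+1/L)$, where $\eta$ and $L$ are arbitrary.
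\end{proof}

This leads to our first main result.

\begin{thm}\label{Main}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $V$ and $B$ be bounded Borel functions with $[V]\le\epsilon_0$, and let $V_n,B_n$ be mollifications. Consider (\ref{SPDE}) with the drifts (\ref{drift}).
\begin{itemize}
\item[(i)] The form $\cE_\nu$ is closable. The stationary solutions $u^n$ converge in law in $C([0,T]\times[0,1])$ to the stationary Markov process $u$ associated with its closure.
\item[(ii)] The convergence holds jointly with any finite family of noise variables $W_t(h)$, $h\in H$. In the limit these are measurable functions of $u$, and
$$
\lim_{t\to0}t^{-1}E\langle u_t-u_0,h\rangle^2=2\|h\|_H^2 .
$$
\item[(iii)] Let $w\in C[0,1]$, and let $\eta$ be a real random variable without atoms, independent of $W$. Then the solutions with initial and boundary data $w+\eta$ converge in the sense of finite-dimensional distributions in $(t,x)$.
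\end{itemize}
None of these limits depends on the mollifiers.
\end{thm}

By (ii), for $h\in C_c^\infty(0,1)$ the integrals $\int_0^t\langle b_n(u^n_r),h\rangle dr$ also converge jointly. So $u$ satisfies the weak form of (\ref{SPDE}) with their limit as the drift term.

\begin{proof}
(i) Suppose $(0,G)\in\mathbb G(\mu)$. Take a sequence in $C^1_b$ which approximates this pair, and run through it slowly as $n\to\infty$. This gives $F_n\to0$ and $DF_n\to G$ weakly along $\mu_n$. By Proposition \ref{key}, $G=0$. Hence $\cE_\nu$ is closable.

Next let $F_n\to F$ weakly with $\liminf\cE_n(F_n)<\infty$. By density we may assume $F_n\in C^1_b$. Pass to a subsequence which attains the lower limit and along which $DF_n\to G$ weakly. By Proposition \ref{key}, $(F,G)\in\mathbb G(\nu)$. Therefore
$$
\cE_\nu(F)=\|G\|_{L^2(\nu;H)}^2\le\liminf\cE_n(F_n).
$$
Theorem \ref{KS} and Lemma \ref{tight} give (i).

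(ii) The function $L(u)=\langle u,h\rangle$ lies in the domain of each form and has energy $\|h\|_H^2$. The formula for small $t$ follows from the spectral theorem. Let $\mathcal L_n$ and $\mathcal L$ be the generators, and put $F_n=\lambda(\lambda-\mathcal L_n)^{-1}L$. By Theorem \ref{KS}, $F_n$ converges strongly to $F=\lambda(\lambda-\mathcal L)^{-1}L$. The martingale
$$
M^n_t=F_n(u^n_t)-F_n(u_0^n)-\lambda\int_0^t(F_n-L)(u^n_r)dr=\sqrt2\int_0^t\langle DF_n(u_r^n),dW_r\rangle
$$
satisfies
$$
\frac1{2t}E|M^n_t-\sqrt2\,W_t(h)|^2=\cE_n(L-F_n)=\|h\|_H^2-\lambda\int(L-F_n)(2L-F_n)\,d\nu_n .
$$
The right hand side converges to $\cE_\nu(L-F)$, which tends to zero as $\lambda\to\infty$. By strong convergence, we may replace $F_n$ and $L$ in the first expression for $M_t^n$ by fixed bounded continuous functions, with a small error. Thus, to any accuracy in $L^2$ and for all large $n$, $W_t(h)$ is one fixed bounded continuous functional of $u^n$. This proves (ii).

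(iii) Let $f$ be a bounded, continuous and nondecreasing function of finitely many values $u(t_j,x_j)$. Let $P_n(c)$ be its expectation for the solution with data $w+c$. Given $c<c'$, use the boundary values of $w+(c+c')/2$ to define $\cX$ and $\nu_n$. Choose a bounded continuous $\phi\ge0$ on $\cX$, not identically zero, which vanishes unless $w+c\le u\le w+c'$. By comparison, the stationary solution satisfies
$$
P_n(c)\le\frac{E[\phi(u^n_0)f(u^n)]}{E[\phi(u_0^n)]}\le P_n(c').
$$
The middle term converges, by (i) and because $\nu$ has full support. Hence $\limsup P_n(c)\le\liminf P_n(c')$. The open intervals $(\liminf P_n(c),\limsup P_n(c))$ are therefore pairwise disjoint, and $P_n(c)$ converges for all but countably many $c$. Since $\eta$ has no atoms, $EP_n(\eta)$ converges.

The same comparison shows that the values $u^n(t_j,x_j)$ are tight for each $c$, and hence for the random shift. Functions $f$ of the above kind determine the law, so (iii) follows. Independence of the mollifiers follows by interlacing two sequences.
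\end{proof}

\begin{cor}\label{examples}
(a) Let $1\le q<\infty$. Every compactly supported $b\in\mathcal B^{-3+1/q}_{q,1}$ can be written as $b=\frac12V'''+B'$ with $V,B$ as in Theorem \ref{Main}.

(b) For small $|\gamma|$, Theorem \ref{Main} applies to $V=\gamma1_{(0,\infty)}$ and $B=0$, that is, to $b=\frac\gamma2\delta''$. The limit is reversible for the skew Brownian bridge with parameter $(1+e^{2\gamma})^{-1}$.
\end{cor}

\begin{proof}
(a) Let $U'''=2b$, and let $\chi\in C_c^\infty$ equal one near the support of $b$. Then $\chi U\in\mathcal B^{1/q}_{q,1}$. The norm of this space dominates the $q$-variation norm \cite{BP}, and $C_c^\infty$ is dense in it. By Lemma \ref{carleson} there is $U_0\in C^\infty_c$ such that $V=\chi U-U_0$ satisfies $[V]\le\epsilon_0$. The remainder $b-\frac12V'''$ lies in $C_c^\infty$, so it has a bounded primitive $B$.

(b) The total variation of $V$ is $|\gamma|$, and $s$ and $m$ are those of skew Brownian motion.
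\end{proof}

The decomposition in (a) is not unique, and the counterterm depends on it. Choosing it amounts to fixing the finite part of the renormalisation.

\section{Freezing when the drift is critical and large}\label{Large}

Let $\mathcal M$ be the set of $2\pi$-periodic measurable $m$ with $|\log m|\le2$. With the metric of $L^1(0,2\pi)$ it is a complete metric space. Each $m\in\mathcal M$ is the speed density of a periodic $V$ with $|V|\le1/2$, determined by $s^{-1}(y)=\int_0^y\sqrt m$ and $V=-\frac14\log m\circ s$.

Fix a compact interval $I\subset(0,1)$. Let $\mathcal A$ consist of the $F\in C^1_b(L^2(I))$ such that $F(y+2\pi)=F(y)$ and $D_xF(y)$ is a bounded continuous function on $C(I)\times I$. Under $E^m_{x,c}$, let $y$ start from $y(x)=c$ and run as two independent diffusions with speed density $m$, one to each side of $x$. For a positive periodic function $\Lambda$, which plays the role of a friction, put
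$$
\cQ_{m,\Lambda}(F)=\int_I\int_0^{2\pi}E^m_{x,c}|D_xF|^2\,\frac{dc}{\Lambda(c)}\,dx .
$$
For fixed $F\in\mathcal A$, the time change representation shows that $\cQ_{m,1}(F)$ is continuous in $m\in\mathcal M$.

By reversibility, the measure $\int_\R m(c)P^m_{x,c}\,dc$ does not depend on $x$. On $I=[x_1,x_2]$, the bridge has density
$$
k_{x_1}(s(g_0),y(x_1))\,k_{1-x_2}(y(x_2),s(g_1))/k_1(s(g_0),s(g_1))
$$
with respect to this measure. By the Gaussian bounds, the sum of this density over the shifts $y+2\pi j$ is bounded. Hence
\begin{equation}\label{dom}
\int\|DF(s(u))\|^2\,d\mu\le C_I\,\cQ_{m,1}(F),\qquad F\in\mathcal A .
\end{equation}

We first describe the effect of one fast scale. Let $m(c,\zeta)>0$, $\Lambda(c,\zeta)>0$ and $\tau(c)$ be smooth and $2\pi$-periodic in each variable. A bar denotes the mean over $\zeta$. For fixed $c$, let $(Y_r)_{r\in\R}$ be the two-sided diffusion with speed density $m(c,\cdot)/\bar m(c)$, with $Y_0$ \emph{uniform} on $[0,2\pi]$. Put
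\begin{equation}\label{cell}
\Xi=\int_\R e^{-|r|/8}\cos\frac{Y_0+Y_r}2\,dr,\qquad
\frac1{\Lambda^*(c)}=\frac{(1+\tau E\Xi)^2}{\bar\Lambda}+\tau^2E\frac{\Var(\Xi|Y_0)}{\Lambda(c,Y_0)} .
\end{equation}

\begin{lemma}\label{homog}
Let $m_N(c)=m(c,Nc)$ and $\Lambda_N(c)=\Lambda(c,Nc)$. For $F\in\mathcal A$ there are $F_N\in\mathcal A$ with $\|F_N-F\|_\infty\to0$ and $\cQ_{m_N,\Lambda_N}(F_N)\to\cQ_{\bar m,\Lambda^*}(F)$.
\end{lemma}

\begin{proof}
The function $E[\Xi|Y_0=\zeta]$ is given by a resolvent on a circle, so it is smooth in $(c,\zeta)$. Let $\chi(c,\zeta)$ be smooth and periodic with
$$
\partial_\zeta\chi=\frac\Lambda{\bar\Lambda}(1+\tau E\Xi)-1-\tau E[\Xi|Y_0=\zeta].
$$
This is possible because the right hand side has mean zero in $\zeta$. Put $K_N(c,r)=\tau(c)\frac{N^2}{\bar m(c)}\exp\{-\frac{N^2|r|}{8\bar m(c)}\}$ and
$$
T_Ny(x)=y(x)+\frac{\chi(y(x),Ny(x))}N+\frac1N\int_IK_N(y(x),x'-x)\sin\frac{N(y(x)+y(x'))}2\,dx' .
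$$
Then $F_N=F\circ T_N$ belongs to $\mathcal A$, and $\|F_N-F\|_\infty\le C/N$.

When we differentiate the sine, $y(x)$ and $y(x')$ each contribute one half of a cosine. The kernel $K_N$ has bounded mass and concentrates on $|x-x'|\lesssim N^{-2}$. Derivatives in the slow variable $c$ contribute $O(1/N)$. So $D_xF_N$ is uniformly bounded, and
\begin{align*}
D_xF_N(y)=D_xF(y)\Big[&1+\partial_\zeta\chi(y(x),Ny(x))\\
&+\int_IK_N(y(x),x'-x)\cos\frac{N(y(x)+y(x'))}2dx'\Big]+o(1),
\end{align*}
uniformly for $y$ in compact subsets of $C(I)$.

Fix $x$ in the interior of $I$. Suppose that $c_N\to c$, and that $Nc_N\to\zeta$ modulo $2\pi$. Under $P^{m_N}_{x,c_N}$ the path $y$ converges in law to $P^{\bar m}_{x,c}$, since the clocks converge. The rescaled path $r\mapsto Ny(x+r\bar m(c_N)/N^2)$, shifted by a multiple of $2\pi$, converges to $Y$ started at $\zeta$. The two limits are independent, because a Brownian motion is asymptotically independent of its blow-up at time zero. Therefore $E^{m_N}_{x,c_N}|D_xF_N|^2$ converges to
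$$
E^{\bar m}_{x,c}|D_xF|^2\cdot\Big[\frac{\Lambda(c,\zeta)^2}{\bar\Lambda(c)^2}(1+\tau E\Xi)^2+\tau^2\Var(\Xi|Y_0=\zeta)\Big].
$$
This holds along all such sequences and subsequences. So this continuous expression, evaluated at $(c,Nc)$, approximates $E^{m_N}_{x,c}|D_xF_N|^2$ uniformly in $c$. Divide by $\Lambda_N(c)$ and integrate in $c$ and $x$. Averaging over the fast variable gives (\ref{cell}).
\end{proof}

For the speed density $1+\varepsilon\cos\zeta$, we compute in the Appendix that
\begin{equation}\label{numbers}
E\Xi=2\varepsilon+O(\varepsilon^2),\qquad E\Var(\Xi|Y_0)=16+o(1).
\end{equation}
Suppose that $\Lambda/\bar\Lambda=1+O(\varepsilon)$, and choose $\tau=-\varepsilon/8$. Then (\ref{cell}) becomes
\begin{equation}\label{gain}
\Lambda^*=\bar\Lambda\,\big(1+\varepsilon^2/4+o(\varepsilon^2)\big).
\end{equation}

We want to repeat this gain without letting $m$ leave $[e^{-2},e^2]$. For this we need a function $\phi\in C_c^\infty((e^{-2},e^2))$ with
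\begin{equation}\label{hardy}
0\le\phi\le1,\qquad\phi(1)>0,\qquad m^2\phi''(m)+\phi(m)\ge0 .
\end{equation}
It exists because the coefficient $1$ of $\phi$ exceeds the Hardy constant $1/4$. Indeed, if $\phi(m)=\sqrt m\,g(\log m)$, then $m^2\phi''+\phi=\sqrt m\,(g''+\frac34g)(\log m)$. The function $\cos(\sqrt3t/2)1_{\{|t|\le\pi/\sqrt3\}}$ satisfies $g''+\frac34g\ge0$ as a distribution, and $\pi/\sqrt3<2$. We take for $g$ a small multiple of a mollification of it.

\begin{lemma}\label{iterate}
Let $\lambda\ge0$. Let $m\in\mathcal M$ and $\psi:\R\to[0,1]$ be smooth and $2\pi$-periodic. For every $F\in\mathcal A$ and $\eta>0$ there are $F'\in\mathcal A$ and a smooth $m'\in\mathcal M$, equal to $m$ on $\{\psi=0\}$, such that
$$
\|F'-F\|_\infty<\eta,\qquad\cQ_{m',1}(F')<\cQ_{m,\,1+\lambda\psi^2\phi(m)}(F)+\eta .
$$
\end{lemma}

\begin{proof}
The case $\lambda=0$ is trivial. Fix $\lambda_0$. We find $\varepsilon_0>0$ such that, for $\lambda\le\lambda_0$, the statement for $\lambda$ implies the statement for $\lambda+\varepsilon_0^2/8$. This suffices, since the statement becomes stronger as $\lambda$ increases.

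Choose $\vartheta\in C_c^\infty((e^{-2},e^2))$ with values in $[0,1]$ and equal to one on the support of $\phi$. Put $\varepsilon(c)=\varepsilon_0\psi(c)\vartheta(m(c))$, $\tau=-\varepsilon/8$, and
$$
m(c,\zeta)=m(c)(1+\varepsilon(c)\cos\zeta),\qquad\Lambda(c,\zeta)=1+\lambda\psi(c)^2\phi(m(c,\zeta)).
$$
For small $\varepsilon_0$ we have $m_N\in\mathcal M$, and $m_N=m$ on $\{\psi=0\}$. Taylor's formula, (\ref{gain}) and (\ref{hardy}) give
\begin{align*}
\Lambda^*&=1+\lambda\psi^2\phi(m)+\frac{\varepsilon^2}4\Big(1+\lambda\psi^2\big(m^2\phi''(m)+\phi(m)\big)+o(1)\Big)\\
&\ge1+\lambda\psi^2\phi(m)+\frac{\varepsilon^2}8\ \ge\ 1+\Big(\lambda+\frac{\varepsilon_0^2}8\Big)\psi^2\phi(m).
\end{align*}
The term $o(1)$ depends only on the numbers $m(c),\psi(c),\lambda,\varepsilon(c)$, and tends to zero uniformly as $\varepsilon_0\to0$. So $\varepsilon_0$ depends only on $\lambda_0$. Now take $N$ large in Lemma \ref{homog}, and apply the statement for $\lambda$ to $m_N$ and $F_N$.
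\end{proof}

We can now prove the second main result.

\begin{thm}\label{Freeze}
There is a dense $G_\delta$ subset of $\mathcal M$ such that the corresponding functions $V$, which satisfy $|V|\le1/2$, have the following property. Let $V_n\to V$ and $B_n\to B$ boundedly, with $V_n,B_n$ smooth. Then the stationary solutions of (\ref{SPDE}) with the drifts (\ref{drift}) converge in law in $C([0,T]\times[0,1])$ to the field
$$
u(t,x)=u(0,x),\qquad u(0,\cdot)\sim\nu .
$$
\end{thm}

\begin{proof}
For $F\in\mathcal A$ and $\eta>0$, let $\mathcal O(F,\eta)$ be the set of $m\in\mathcal M$ for which some $F'\in\mathcal A$ satisfies $\|F'-F\|_\infty<\eta$ and $\cQ_{m,1}(F')<\eta$. This set is open. We show that it is dense.

Let $m\in\mathcal M$ be smooth. Let $\psi_0$ be smooth and periodic with values in $[0,1]$, equal to one on some interval, and supported on a set of small measure in each period. Put $\tau=0$ and
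$$
m(c,\zeta)=(1-\psi_0(\zeta))m(c)+\psi_0(\zeta),\qquad\Lambda(c,\zeta)=1+\lambda\psi_0(\zeta)^2\phi(m(c,\zeta)).
$$
Since $\phi(1)>0$, we have $\Lambda^*=\bar\Lambda\to\infty$ uniformly as $\lambda\to\infty$. Choose $\lambda$ so that $\cQ_{\bar m,\Lambda^*}(F)<\eta/2$. Apply Lemma \ref{homog} with $N$ large, and then Lemma \ref{iterate} to $m_N$ and $F_N$, with $\psi=\psi_0(N\,\cdot)$. We obtain an element of $\mathcal O(F,\eta)$ which differs from $m$ only on a set of small measure. This proves density.

Intersect the sets $\mathcal O(F,1/j)$ over all $j$, all intervals $I$ with rational endpoints, and the functions $F(y)=\int_I\cos y$ and $F(y)=\int_I\sin y$. By Baire's theorem the intersection is a dense $G_\delta$. Let $m$ belong to it. Take one of these $F$, some $\eta=1/j$, and a corresponding $F'$. By (\ref{energy}), (F2) and (\ref{dom}),
$$
\limsup_nE|F'(s_n(u^n_t))-F'(s_n(u^n_0))|^2\le Ct\int\|DF'(s(u))\|^2d\mu\le C_It\eta .
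$$
By Lemma \ref{tight} the solutions are tight. Since $\eta$ is arbitrarily small, any limit point $u$ satisfies $F(s(u_t))=F(s(u_0))$ almost surely. As this holds for all the chosen $F$, the difference $s(u(t,x))-s(u(0,x))$ takes values in $2\pi\mathbb Z$. It is continuous and vanishes at $t=0$, so it is zero. Finally, $u_0$ has law $\lim\nu_n=\nu$.
\end{proof}

Such $m$ accumulate at $m=1$. A diagonal argument therefore gives smooth $V_n$ with $|V_n|\le1/2$ and $V_n\to0$ in $L^1_{loc}$ for which, with $B_n=0$, the stationary solutions converge to a motionless Brownian bridge.

\section{Appendix}

We prove (\ref{numbers}). We have $E[\Xi|Y_0=\zeta]=2\,\mathrm{Re}\,(e^{i\zeta/2}w(\zeta))$, where $w$ is the $4\pi$-periodic solution of
$$
\frac18w-\frac{w''}{2(1+\varepsilon\cos\zeta)}=e^{i\zeta/2}.
$$
The solution is smooth in $\varepsilon$, so $w=4e^{i\zeta/2}+\varepsilon w_1+O(\varepsilon^2)$, where
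$$
\tfrac18w_1-\tfrac12w_1''=\tfrac12\cos\zeta\;e^{i\zeta/2}=\tfrac14\big(e^{-i\zeta/2}+e^{3i\zeta/2}\big).
$$
Thus $w_1=e^{-i\zeta/2}+\frac15e^{3i\zeta/2}$. Averaging over $\zeta$ gives $E\Xi=2\varepsilon+O(\varepsilon^2)$.

The variable $\Xi$ is a bounded continuous functional of $Y$, so it suffices to compute the variance at $\varepsilon=0$. In that case $\Xi=\mathrm{Re}\,(e^{iY_0}(A_++A_-))$, where $A_\pm$ are independent of each other and of $Y_0$, and are distributed as
$$
A=\int_0^\infty e^{-r/8}e^{i\beta_r/2}dr
$$
for a standard Brownian motion $\beta$. Since $Ee^{i\beta_r/2}=e^{-r/8}$,
$$
EA=4,\qquad E|A|^2=2\int_0^\infty\!\!\int_0^\infty e^{-r/4}e^{-r'/4}\,dr\,dr'=32 .
$$
Averaging over the uniform phase $Y_0$ gives $E\Var(\Xi|Y_0)=2\cdot\frac12\,(32-16)=16$.

\end{document}
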